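\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{repmain}{Theorem \ref{thm:main}}
\newtheorem*{repscl}{Corollary \ref{cor:scl}}
\newtheorem*{repmazur}{Corollary \ref{cor:mazur}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\scl}{scl}

\begin{document}

\title{Stein handlebodies and orientation reversal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study 4-dimensional handlebodies which satisfy Eliashberg's Stein condition for both orientations. If every 2-handle has one unit of framing to spare, we show that the handlebody is aspherical and has word-hyperbolic fundamental group. We also show that the Thurston--Bennequin numbers of a knot in $\#^n(S^1\times S^2)$ and its mirror sum to at most four times its stable commutator length, and that no nontrivial Mazur diagram is Stein for both orientations. The main tool is a comparison between HOMFLY invariants of cables and integrals over large unitary groups.
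\end{abstract}

\section{Introduction}

A compact oriented 4-manifold is a Stein domain exactly when it can be built from 0- and 1-handles by attaching 2-handles along a Legendrian link, with framings one less than the contact framings \cite{Eliashberg,Gompf}. This condition depends on the orientation. We call a handlebody \emph{two-sided} if its handle decomposition satisfies the condition for both orientations, and we ask what this forces on its topology.

For closed complex surfaces the analogous question goes back to Beauville \cite{Beauville}. By work of Leung \cite{Leung} and Kotschick \cite{Kotschick}, a surface which is complex for both orientations is ruled, has vanishing Chern numbers, or is covered by the bidisk. Draghici \cite{Draghici} took up the question for closed symplectic manifolds. In the Stein setting there are many examples. The disk bundles of Euler number $e$ over a surface of genus $g$ with $|e|\leq 2g-2$ are two-sided \cite{Gompf}, and Costantino \cite{Costantino} used branched shadows to build Stein fillings for both orientations of various 3-manifolds.

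Much less is known about obstructions. Every knot in $S^3$ satisfies
\begin{equation}\label{eq:S3}
tb(K)+tb(\overline K)\leq -2
\end{equation}
for all Legendrian representatives of $K$ and its mirror. In fact Dynnikov and Prasolov \cite{DP} proved that the largest value of the left side is minus the arc index. So $B^4$ is the only two-sided handlebody without 1-handles. Once 1-handles are present, \eqref{eq:S3} fails, and we know of no earlier restriction on the homotopy type. For a single orientation there is none: Akbulut and Yasui \cite{AY} showed that any 2-handlebody can be made Stein without changing its fundamental group or intersection form.

We show here that two orientations together act like a curvature condition. For a knot $K\subset\#^n(S^1\times S^2)$, the sum $s(K)=tb(K)+tb(\overline K)$ makes sense as a difference of two contact framings, even if $K$ is not nullhomologous. Each attaching circle of a two-sided handlebody has $s\geq2$. We say the handlebody is \emph{strictly two-sided} if one can arrange that $s\geq3$ on every attaching circle.

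\begin{repmain}
A strictly two-sided handlebody is aspherical, and its fundamental group is word-hyperbolic.
\end{repmain}

In particular its fundamental group is torsion-free, and it cannot be simply connected with $b_2>0$. The disk bundles above are strictly two-sided when $g\geq2$. The example $T^2\times D^2$ shows that hyperbolicity can fail when $s=2$.

Along the way we find a replacement for \eqref{eq:S3} which depends only on the homotopy class of the knot. Theorem \ref{thm:surface} gives the general form, and the following is a special case.

\begin{repscl}
If $K\subset\#^n(S^1\times S^2)$ represents an element $w$ of the commutator subgroup of the free group, then $tb(K)+tb(\overline K)\leq4\scl(w)$.
\end{repscl}

This is sharp for $w=[x_1,y_1]\cdots[x_g,y_g]$. With only one 1-handle we obtain a complete classification, with no strictness assumption.

\begin{repmazur}
A two-sided handlebody with at most one 1-handle is diffeomorphic to $B^4$ or $S^1\times B^3$.
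\end{repmazur}

These results have two limitations. They concern a single handle decomposition, so they say nothing about a manifold whose two Stein structures come from different decompositions. Also, we do not prove asphericity in the borderline case $s=2$ in general; see Proposition \ref{prop:basis} and Conjecture \ref{conj}.

The idea of the proof is that a positive contact structure bounds the HOMFLY polynomial at $a=\infty$, while a negative one bounds it at $a=0$. After a change of variables these become orders of vanishing along the two axes of a plane. On the diagonal of that plane, the invariant is one of the integrals over $U(N)$ studied by Magee and Puder \cite{MP}. Hence these integrals decay as $N\to\infty$, at a rate set by $s$. When $s\geq3$ the decay is fast enough that we can integrate, formally, over the matrices for which each relator equals a prescribed scalar. The freedom to choose these scalars rules out essential spheres.

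Section \ref{sec:background} collects background material. Section \ref{sec:invariant} constructs the link invariant and proves the bounds on it, and Section \ref{sec:cables} applies them to cables to get the decay estimate and Corollary \ref{cor:scl}. Theorem \ref{thm:main} is proved in Section \ref{sec:aspherical} and Corollary \ref{cor:mazur} in Section \ref{sec:one}.

All handlebodies are compact and oriented, with one 0-handle and no handles of index above 2. We write $M=\#^n(S^1\times S^2)$ and $F=\pi_1(M)$. The symbol $O(\cdot)$ refers to $N\to\infty$ with all other data fixed.

\section{Legendrian links, skein theory, and unitary groups}\label{sec:background}

\subsection{Bi-Legendrian links}

Up to isotopy, $M$ has one tight contact structure for each orientation; see \cite[Section 1]{Gompf}. It is convenient to fix a link and move the contact structures.

\begin{defn}
A \emph{bi-Legendrian link} is a link $L\subset M$ together with a positive tight contact structure $\xi_+$ and a negative tight contact structure $\xi_-$, such that $L$ is Legendrian for both. If $f_\pm(K)$ are the two contact framings of a component $K$, its \emph{spread} is the integer
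\[ s(K)=f_+(K)-f_-(K). \]
\end{defn}

This amounts to choosing Legendrian representatives of $L$ and of its mirror, and $s(K)=tb(K)+tb(\overline K)$ when $K$ is nullhomologous. Stabilizing $K$ for either contact structure lowers $s(K)$ by one. The spread is the total number of turns that $\xi_+$ makes relative to $\xi_-$ along $K$, so it can be computed arc by arc.

We will use two constructions repeatedly. First, any knot or arc disjoint from $L$ can be made Legendrian for both structures, by isotopies of $\xi_\pm$ supported away from $L$. Second, a finite cover of $M$ is again a connected sum of copies of $S^1\times S^2$, and $\xi_\pm$ lift to Stein fillable, hence tight, structures. A lift of $K$ of degree $d$ has spread $d\cdot s(K)$.

\begin{defn}
Let $X$ be obtained from $\natural^n(S^1\times B^3)$ by attaching 2-handles along $L=K_1\cup\dots\cup K_m$ with framings $\varphi_i$. Then $X$ is \emph{two-sided} if $L$ has a bi-Legendrian structure with $f_-(K_i)<\varphi_i<f_+(K_i)$ for all $i$. It is \emph{strictly two-sided} if this structure can be chosen with $s(K_i)\geq3$ for all $i$.
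\end{defn}

After stabilizing, the first condition says that the decomposition satisfies the hypotheses of Eliashberg's theorem \cite[Theorem 1.3]{Gompf} for both $X$ and $-X$.

\subsection{The HOMFLY polynomial}

For framed oriented links in $S^3$, let $\langle L\rangle$ be determined by $\langle L_+\rangle-\langle L_-\rangle=z\langle L_0\rangle$ and $\langle\emptyset\rangle=1$, together with the rules that a positive twist of the framing multiplies by $a$ and a split 0-framed unknot multiplies by $\delta=(a-a^{-1})/z$. The following combines the HOMFLY bound on $tb$ with Rutherford's description of the extreme coefficient.

\begin{thm}[{\cite[Lemma 4.1 and Theorem 4.1]{Rutherford}}]\label{thm:rulings}
Let $L$ be an oriented Legendrian link in the standard $\mathbb{R}^3$, with its contact framing, whose front has $c$ left cusps. Then $\langle L\rangle\in\mathbb{Z}[z^{\pm1},a^{-1}]$. Its coefficient of $a^0$ is $\sum_\rho z^{\#\mathrm{switches}(\rho)-c}$, summed over the oriented normal rulings $\rho$ of the front.
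\end{thm}

We work in the field $\F=\mathbb{Q}(u,v)$, setting
\[ a=\frac uv,\qquad z=u^2-v^2,\qquad\delta=\frac1{uv}. \]
Taking the mirror image exchanges $u$ and $v$. Let $\cO$ be the local ring of rational functions regular at $u=v=0$, and put $\cR=\cO[1/uv]$. Let $\cO_u$ and $\cO_v$ be the valuation rings of $\ord_u$ and $\ord_v$, the orders of vanishing along the axes. Theorem \ref{thm:rulings} says that $\langle L\rangle\in\cO_v$ and computes it modulo $v$. Since $\cO$ is a unique factorization domain,
\begin{equation}\label{eq:ufd}
\cR\cap\cO_u\cap\cO_v=\cO.
\end{equation}
The \emph{classical value} of $f\in\cR$ is $f_0(N)=f(N^{-1/2},N^{-1/2})$, which is defined for large $N$. Here $a$, $z$ and $\delta$ become $1$, $0$ and $N$.

\begin{lem}\label{lem:diagonal}
If $f\in\cR$ has $\ord_uf\geq\alpha$ and $\ord_vf\geq\beta$, then $f_0=O(N^{-(\alpha+\beta)/2})$.
\end{lem}
\begin{proof}
By \eqref{eq:ufd} we have $f\in u^\alpha v^\beta\cO$.
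\end{proof}

\subsection{Traceless tensors}\label{sub:tensors}

We recall some facts about $U(N)$, valid when $N$ is large compared to the degrees involved; see \cite{Koike}. Let $V=\mathbb{C}^N$ and $V_{k,l}=V^{\otimes k}\otimes\overline V^{\otimes l}$, and write $g_{k,l}$ for the action of $g\in U(N)$.

The irreducible summands of $V_{k,l}$ are the representations $V_{[\lambda,\mu]}$ indexed by partitions with $|\lambda|=k-j$ and $|\mu|=l-j$ for some $j\geq0$. The dimension of $V_{[\lambda,\mu]}$ is a polynomial in $N$ of degree $|\lambda|+|\mu|$. The summands with $j=0$ make up the \emph{traceless tensors}, the common kernel of all contractions. As a representation of $U(N)\times S_k\times S_l$, this subspace is
\begin{equation}\label{eq:SW}
\bigoplus_{|\lambda|=k,\ |\mu|=l}V_{[\lambda,\mu]}\otimes S^\lambda\otimes S^\mu .
\end{equation}
Let $\pi_{k,l}$ be the orthogonal projection onto it. For $\sigma\in S_k\times S_l$, put $|\sigma|=k+l$ and define
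\[ W_\sigma(g)=\tr\big(\pi_{k,l}\,\sigma g_{k,l}\big),\qquad
W_\sigma(g;h)=\tr\big(\pi_{k+1,l}\,(gh\otimes\sigma g_{k,l})\big). \]
For $(k,l)=(1,0)$ we have $W_\sigma(g)=\tr g$. The projection $\pi_{k,l}$ was used to study integrals of words by Magee \cite{Magee} and by Magee and de la Salle \cite{MdlS}.

Send a basis of $F$ to independent Haar random elements of $U(N)$. Every $w\in F$ then becomes a random matrix, and we write $\E$ for the expectation. It does not depend on the basis, since Nielsen moves preserve Haar measure.

\section{The HOMFLY invariant of links in $M$}\label{sec:invariant}

Gilmer and Zhong \cite{GZ1,GZ2} showed that links in $M$ have a HOMFLY invariant with values in rational functions. We need control of its denominators, so we construct it directly.

\subsection{Closing up along spheres}

Write $S^3=B\cup_SB'$, and fix on the sphere $S$ a set of framed points, $k$ of each sign. Let $\mathcal V$ and $\mathcal V'$ be the skein modules over $\cR$ of tangles in $B$ and $B'$ with these endpoints.

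\begin{lem}\label{lem:perfect}
The modules $\mathcal V$ and $\mathcal V'$ are free of rank $k!$, and the pairing $(x,y)\mapsto\langle x\cup y\rangle$ is perfect.
\end{lem}
\begin{proof}
Identify each ball with a cylinder having the positive points on one end and the negative points on the other. Each module is then spanned by the positive permutation braids $T_\sigma$ with $\sigma\in S_k$ \cite{MT}.

For a $k$-strand braid $\beta$, the Ocneanu trace $\delta^{-k}\langle\hat\beta\rangle$ is a polynomial in $z$ and $a/\delta=u^2$ \cite{Jones}. On $u=v$ it equals $u^{2(k-c)}$, where $c$ is the number of components of $\hat\beta$. So the matrix with entries $\delta^{-k}\langle\widehat{T_\sigma T_\tau}\rangle$ has entries in $\cO$ and is a permutation matrix at the origin. It is therefore invertible over $\cO$.
\end{proof}

Let $S_1,\dots,S_n\subset M$ be the belt spheres of the 1-handles, and let $L$ be a framed oriented link transverse to them. If some $L\cdot S_j$ is nonzero, put $\langle L\rangle=0$. Otherwise, cut $M$ along each $S_j$ and fill the two copies of $S_j$ with balls $B_j$ and $B_j'$, obtaining $S^3$. Insert the canonical element $\sum_bb\otimes b^*\in\mathcal V\otimes\mathcal V'$ of the pairing into each pair of balls, and evaluate in $S^3$. This defines $\langle L\rangle\in\cR$.

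\begin{lem}
The element $\langle L\rangle$ is an isotopy invariant and satisfies the skein relations. Reversing the orientation of $M$ exchanges $u$ and $v$.
\end{lem}
\begin{proof}
Suppose we move $S_j$ across a collar which meets $L$ in a tangle $T$. The two cuts insert $\sum b\otimes(b^*\cup T)$ and $\sum(T\cup c)\otimes c^*$ into the complement of the collar. Both are dual to the bilinear form $(x,y)\mapsto\langle x\cup T\cup y\rangle$, so they are equal.

At any moment of an isotopy we may therefore choose parallel copies of the $S_j$ transverse to the link. They remain transverse at nearby times, so $\langle L\rangle$ is locally constant. The other claims follow from the corresponding ones in $S^3$.
\end{proof}

\subsection{The classical value}

\begin{prop}\label{prop:classical}
If the components of $L$ represent the conjugacy classes of $w_1,\dots,w_m\in F$, then $\langle L\rangle_0=\E[\tr w_1\cdots\tr w_m]$ for all large integers $N$.
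\end{prop}
\begin{proof}
The product of traces is a contraction of tensors, one for each generator. If $L$ crosses $S_j$ positively $k$ times and negatively $l$ times, the $j$th tensor is $g_{k,l}$. Its Haar integral is the orthogonal projection onto the invariants of $V_{k,l}$.

This projection vanishes if $k\neq l$. If $k=l\leq N$, the invariants have a basis indexed by the $k!$ matchings of positive with negative points, and the inner product of two matchings is $N$ raised to the number of loops they form. The projection is the sum over pairs of matchings weighted by the inverse Gram matrix; this is the Weingarten formula \cite{CS}. A link in $S^3$ with $c$ components has classical value $N^c$, so this is exactly the classical value of our construction.
\end{proof}

\subsection{The Legendrian bound}

For $n=1$ the next bound is due to Lavrov and Rutherford \cite{LR}, who also used rulings.

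\begin{prop}\label{prop:bound}
If $L$ is Legendrian for $\xi_+$ and has its contact framing, then $\langle L\rangle\in\cO_v$. If instead this holds for $\xi_-$, then $\langle L\rangle\in\cO_u$.
\end{prop}
\begin{proof}
By symmetry it suffices to treat $\xi_+$. By \cite[Theorem 2.2]{Gompf} we may put $L$ in standard form. This is a front in a box, in which each 1-handle identifies a group of endpoints on the left side with a group on the right side. We may assume that each group has $k$ rightward and $k$ leftward strands, for some $k$ depending on the group.

Let $p$ be a matching of the rightward points of a group with the leftward points, and let $cr(p)$ be the number of interlaced pairs of chords of $p$. Choose a front $C_p$ lying to the left of the points which realizes $p$ with $k$ left cusps, no right cusps, and exactly $cr(p)$ crossings. Let $C_p'$ be its reflection, lying to the right. By Theorem \ref{thm:rulings}, the matrix $G=(\langle C_p\cup C'_{p'}\rangle)$ has entries in $\cO_v$.

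An oriented ruling of $C_p\cup C'_{p'}$ is a pair of rulings of the two halves which induce the same matching $q$ in the middle. Hence
\[ G\equiv z^{-k}AA^T\pmod v, \]
where $A_{pq}$ is the sum of $z^{\#\mathrm{switches}}$ over the rulings of $C_p$ inducing $q$. In such a ruling, two interlaced chords of $q$ must cross at a crossing which is not a switch. So $cr(q)\leq cr(p)-\#\mathrm{switches}$. There is one ruling without switches, and it induces $p$. Thus $A$ is triangular with ones on the diagonal, and $G$ is invertible over $\cO_v$.

It follows that the $C_p$ and $C'_{p'}$ are bases over $\F$, and that the canonical element is an $\cO_v$-linear combination of the $C_p\otimes C'_{p'}$. Inserting these at every 1-handle writes $\langle L\rangle$ as an $\cO_v$-linear combination of invariants of Legendrian links in $\mathbb{R}^3$ with their contact framings. These lie in $\cO_v$ by Theorem \ref{thm:rulings}.
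\end{proof}

\section{Cables}\label{sec:cables}

\subsection{A projector for both contact structures}

Fix $k,l\geq0$. We consider tangles in $[0,1]\times\mathbb{R}^2$, with coordinates $(x,y,t)$. At each end they have $k$ rightward points above $l$ leftward points on the $t$-axis, framed by $\partial_t$. Let $\mathcal A$ be their skein algebra over $\cR$, which is free of rank $(k+l)!$ by Lemma \ref{lem:perfect}. Its classical value is the walled Brauer algebra, which for large $N$ is the commutant of $U(N)$ on $V_{k,l}$.

Let $I\subset\mathcal A\otimes\F$ be the ideal spanned by tangles which meet some plane $\{x=c\}$ in fewer than $k+l$ points. The quotient by $I$ is the tensor product of the Hecke algebras on $k$ and $l$ strands, so it has dimension $k!\,l!$ \cite{KM,Brundan}.

Let $\Theta\in\mathcal A$ be the framed right-handed full twist on all the strands. Smoothing a crossing between oppositely directed strands gives an element of $I$, so such crossings may be changed modulo $I$. The framing of each strand contributes a factor of $a$. Therefore
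\begin{equation}\label{eq:twist}
\Theta\equiv a^{k+l}\theta\pmod I
\end{equation}
for a braid $\theta\in B_k\times B_l$.

Let $\Lambda_+\subset\mathcal A\otimes\F$ be the $\cO_v$-span of the tangles which are Legendrian for $dt-y\,dx$, with their contact framings. Let $\Lambda_-$ be the $\cO_u$-span of those which are Legendrian for $dt+y\,dx$. Both are subalgebras. Both contain $B_k\times B_l$, because each contains either a standard generator or its inverse, and these differ by $z$.

Every tangle has a Legendrian representative, so $\Lambda_+$ spans $\mathcal A\otimes\F$. By Theorem \ref{thm:rulings}, $\Lambda_+$ pairs into $\cO_v$ with Legendrian representatives of a basis for the complementary ball. By Lemma \ref{lem:perfect} it is therefore finitely generated, so it is an $\cO_v$-lattice. Likewise $\Lambda_-$ is an $\cO_u$-lattice.

\begin{lem}\label{lem:projector}
There is an element $\Pi\in\mathcal A\cap\Lambda_+\cap\Lambda_-$ with $\Pi I=0$ whose classical value is $\pi_{k,l}$.
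\end{lem}
\begin{proof}
If $k$ or $l$ is zero, take $\Pi=1$. Otherwise let $\eta_\pm\in\Lambda_\pm$ be the Legendrian tangle in which the two adjacent oppositely directed points at each end are joined by a cusp, and all other strands are horizontal. Squaring $\eta_\pm$ produces a standard Legendrian unknot, so
\[ \eta_+^2=a^{-1}\delta\,\eta_+=u^{-2}\eta_+,\qquad \eta_-^2=a\delta\,\eta_-=v^{-2}\eta_- . \]
The two tangles differ only in framing. Hence the idempotents $u^2\eta_+$ and $v^2\eta_-$ are proportional, and so they are equal. Call this element $Q$.

For each rightward strand $i$ and leftward strand $j$, let $Q_{ij}$ be a conjugate of $Q$ by a braid in $B_k\times B_l$ which joins strands $i$ and $j$. Then
\[ \Omega=\sum_{i,j}Q_{ij}\ \in\ \mathcal A\cap\Lambda_+\cap\Lambda_-\cap I . \]
Left multiplication by $\Omega$ has characteristic polynomial $\tau^{k!\,l!}q(\tau)$, where $q$ is its characteristic polynomial on $I$. It preserves $\mathcal A$, $\Lambda_+$ and $\Lambda_-$, so $q$ has coefficients in $\cO$ by \eqref{eq:ufd}.

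The classical value of $\Omega$ is $\Omega_0=N^{-1}\sum c_{ij}$, where $c_{ij}$ is a contraction followed by its adjoint. This operator is positive semidefinite, and its kernel is the space of traceless tensors. The quadratic Casimir acts on $V_{k,l}$ as
\[ (k+l)N+2T-2\sum c_{ij}, \]
where $T$ is the sum of the transpositions in $S_k\times S_l$. It acts on $V_{[\lambda,\mu]}$ as $(|\lambda|+|\mu|)N+O(1)$. So on the summands with $|\lambda|+|\mu|=k+l-2j$, the eigenvalues of $\Omega_0$ are $j+O(1/N)$.

By \eqref{eq:SW}, left multiplication by $\Omega_0$ on the commutant has kernel of dimension exactly $k!\,l!$. Its other eigenvalues tend to positive integers. Hence the classical value of $q(0)$ has a nonzero limit, which means that $q(0)$ is a unit of $\cO$.

Put $\Pi=q(\Omega)/q(0)$. This is a polynomial in $\Omega$ over $\cO$, so it lies in $\mathcal A\cap\Lambda_+\cap\Lambda_-$. It kills $I$ by the Cayley--Hamilton theorem. Its classical value is the spectral projection onto $\ker\Omega_0$.
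\end{proof}

\subsection{The decay estimate}

\begin{prop}\label{prop:decay}
Let $L=K_1\cup\dots\cup K_m\subset M$ be an oriented bi-Legendrian link, where $K_i$ represents $r_i\in F$ and has spread $s_i$.
\begin{enumerate}
\item For all $\sigma_i\in S_{k_i}\times S_{l_i}$,
\[ \E\Big[\prod_iW_{\sigma_i}(r_i)\Big]=O\big(N^{-\frac12\sum s_i|\sigma_i|}\big). \]
\item For each $w\in F$ there is a number $c$, independent of $k_i$, $l_i$ and $\sigma_i$, such that
\[ \E\Big[W_{\sigma_1}(r_1;w)\prod_{i>1}W_{\sigma_i}(r_i)\Big]=O\big(N^{c-\frac12\sum s_i|\sigma_i|}\big). \]
\end{enumerate}
Each of these expectations is the classical value of an element of $\cR$.
\end{prop}
\begin{proof}
Choose braids $\beta_i\in B_{k_i}\times B_{l_i}$ lifting the $\sigma_i$. Replace each $K_i$ by the closure of the pattern $\Pi\beta_i$, using the framing $f_+(K_i)$. Let $h\in\cR$ be the invariant of the resulting linear combination of links. By Proposition \ref{prop:classical} and Lemma \ref{lem:projector}, $h_0$ is the expectation in (1).

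A neighborhood of $K_i$ in $(M,\xi_+)$ is contactomorphic to a neighborhood of the zero section of $J^1(S^1)$, with $f_+$ corresponding to $\partial_t$. After rescaling $y$ and $t$, the closure of any Legendrian tangle fits inside it. Since $\Pi\beta_i\in\Lambda_+$, Proposition \ref{prop:bound} gives $\ord_vh\geq0$.

With respect to the framing $f_-(K_i)$, the same satellite has pattern
\[ \Pi\beta_i\Theta^{s_i}=a^{s_i|\sigma_i|}\,\Pi\beta_i\theta^{s_i}\ \in\ a^{s_i|\sigma_i|}\Lambda_- , \]
by \eqref{eq:twist} and $\Pi I=0$. Applying Proposition \ref{prop:bound} to $\xi_-$ gives $\ord_uh\geq\sum s_i|\sigma_i|$. Now (1) follows from Lemma \ref{lem:diagonal}.

For (2), give the pattern on $K_1$ one more rightward strand at the top, and use the projector for $(k_1+1,l_1)$. Away from a box containing the pattern, let the top strand be $K_1$ itself, and let the other strands lie in a thin framing annulus below it. Replace a short piece of the top strand by a detour $\gamma$ which inserts $w$ into its word. We take $\gamma$ to avoid the annulus, the box, and neighborhoods of the other $K_i$. The invariant $h$ of the result has the expectation in (2) as its classical value.

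In each of the two arguments above, we must now also make $\gamma$ Legendrian, by an isotopy relative to its ends in the complement of those same sets. For $\xi_-$ we first place the $s_1$ twists of the annulus inside the box. These isotopies are chosen once, independently of the patterns, and each changes the framing of the top strand by a fixed integer. So the bounds on $\ord_uh$ and $\ord_vh$ change only by constants.
\end{proof}

Taking a single strand on each component gives
\begin{equation}\label{eq:basic}
\E[\tr r_1\cdots\tr r_m]=O\big(N^{-\frac12\sum s_i}\big).
\end{equation}
Since $\tr1=N$ and $\E|\tr x|^2=1$ for a basis element $x$, we obtain the following.

\begin{cor}\label{cor:easy}
A nullhomotopic bi-Legendrian knot has $s\leq-2$. If two components of a bi-Legendrian link are both freely homotopic to the same basis element of $F$, then $s_1+s_2\leq0$.
\end{cor}

\subsection{Surfaces and stable commutator length}

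\begin{thm}\label{thm:surface}
Let $L\subset M$ be bi-Legendrian, and let $P$ be a compact connected surface with nonempty boundary and $\chi(P)<0$. Suppose that $f:P\to M$ is $\pi_1$-injective and maps the $j$th boundary circle to the component $K_{i(j)}$ with degree $\pm d_j$, where $d_j>0$. Then
\[ \sum_jd_j\,s(K_{i(j)})\leq-2\chi(P). \]
\end{thm}
\begin{proof}
Passing to the orientation cover doubles both sides, so we may assume that $P$ is oriented. By M.~Hall's theorem \cite{Stallings}, $H=f_*\pi_1(P)$ is a free factor of a finite index subgroup $F'\subset F$. Lift $f$ to the corresponding cover of $M$.

In $H$, the boundary circles of $P$ are not proper powers, and no two are conjugate up to inversion. The same holds in $F'$, which retracts onto $H$. So they map with degree $\pm1$ to distinct components $K_j'$ of the preimage of $L$, and $s(K_j')=d_j\,s(K_{i(j)})$. Orient these components as $\partial P$.

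Present $P$ as a disk with $b=1-\chi(P)$ bands, and extend the resulting basis of $H$ to a basis of $F'$. Each band generator appears in the boundary words once with each sign. We have $\E[g_{pq}\bar g_{p'q'}]=\delta_{pp'}\delta_{qq'}/N$, so integrating out a generator cuts its band and contributes $1/N$. The remaining disk contributes $N$. Thus the left side of \eqref{eq:basic} for the link $\bigcup K_j'$ is $N^{1-b}=N^{\chi(P)}$, and the theorem follows.
\end{proof}

As in Magee and Puder's formula for stable commutator length \cite[Corollary 1.11]{MP}, we can now bring in Calegari's extremal surfaces.

\begin{cor}\label{cor:scl}
If a bi-Legendrian knot $K$ represents $w\in[F,F]$, then $s(K)\leq4\scl(w)$.
\end{cor}
\begin{proof}
We may assume that $s(K)>0$, so that $w\neq1$ by Corollary \ref{cor:easy}. Calegari \cite{Calegari} proved that there is a $\pi_1$-injective map of a connected oriented surface $P$, whose boundary covers $w$ with total degree $d>0$, such that $-\chi(P)=2d\scl(w)>0$. Since $d\leq\sum d_j$, Theorem \ref{thm:surface} gives $d\cdot s(K)\leq4d\scl(w)$.
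\end{proof}

The standard attaching circle for a disk bundle over the surface of genus $g\geq1$ has $tb=2g-1$ for both orientations, and its word has $\scl=g-\frac12$. So equality can occur.

\section{Asphericity and hyperbolicity}\label{sec:aspherical}

\subsection{A formal delta function}

We will use the character expansion of the delta function on $U(N)$. This device, and its treatment as a series in $1/N$, come from two-dimensional Yang--Mills theory \cite{Witten,GT}.

Let $\cE_d$ be the space of polynomials of degree at most $d$ in the entries of $g$ and $\bar g$, viewed as functions on $U(N)$. It is spanned by the matrix coefficients of the $V_{[\lambda,\mu]}$ with $|\lambda|+|\mu|\leq d$. Writing $\chi_{[\lambda,\mu]}$ for their characters, put
\[ \omega_d=\sum_{|\lambda|+|\mu|=d}\dim V_{[\lambda,\mu]}\cdot\chi_{[\lambda,\mu]},\qquad D_R=\sum_{d\leq R}\omega_d . \]
Schur orthogonality gives
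\begin{equation}\label{eq:reproduce}
\int_{U(N)}D_R(g)\phi(g)\,dg=\phi(1)\qquad\text{for all }\phi\in\cE_R .
\end{equation}
By \eqref{eq:SW}, each $\chi_{[\lambda,\mu]}$ is a combination of the $W_\sigma$ with coefficients independent of $N$. Therefore
\begin{equation}\label{eq:omega}
\omega_d=\sum_{|\sigma|=d}b_\sigma W_\sigma ,
\end{equation}
where each $b_\sigma$ is a polynomial in $N$ of degree at most $d$.

\begin{lem}\label{lem:telescope}
For $R\geq1$, large $N$, and all $g,h\in U(N)$,
\[ D_R(g)\,(\tr gh-\tr h)=\sum_{|\sigma|\in\{R-1,R\}}b_\sigma W_\sigma(g;h)\ -\ \omega_R(g)\tr h . \]
\end{lem}
\begin{proof}
Fix $h$ and view both sides as functions of $g$. The left side is orthogonal to $\cE_{R-1}$ by \eqref{eq:reproduce}, since $\tr gh-\tr h$ lies in $\cE_1$ and vanishes at $g=1$. The right side is also orthogonal to $\cE_{R-1}$, since it consists of matrix coefficients of traceless tensors of degrees $R$ and $R+1$.

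It remains to see that the difference lies in $\cE_{R-1}$. If $|\sigma|=d$, then $W_\sigma(g;h)$ and $W_\sigma(g)\tr gh$ both agree with $\tr(\sigma g_{k,l})\tr gh$ modulo $\cE_{d-1}$. So modulo $\cE_{R-1}$, both sides equal $(\omega_{R-1}(g)+\omega_R(g))\tr gh-\omega_R(g)\tr h$.
\end{proof}

Let $L$, $r_i$ and $s_i$ be as in Proposition \ref{prop:decay}. For $\zeta\in(S^1)^m$, $\mathbf d\in\mathbb{Z}_{\geq0}^m$ and $w\in F$, set
\[ Z_{\zeta,\mathbf d}(w)=\E\Big[\tr w\ \prod_i\omega_{d_i}(\zeta_i^{-1}r_i)\Big]. \]
We identify this function of $N$ with its expansion in $\mathbb{C}((N^{-1/2}))$. Since $W_\sigma(\zeta_i^{-1}g)=\zeta_i^{l-k}W_\sigma(g)$, it is a Laurent polynomial in $\zeta$ in which the exponent of $\zeta_i$ is at most $d_i$ in absolute value.

Suppose that $L\cup J$ is bi-Legendrian and that $J$ represents $w$; such a $J$ exists for every $w$. Then \eqref{eq:omega} and Proposition \ref{prop:decay}(1) give
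\begin{equation}\label{eq:order}
Z_{\zeta,\mathbf d}(w)=O\big(N^{-\frac12s(J)-\frac12\sum(s_i-2)d_i}\big).
\end{equation}

\begin{prop}\label{prop:Z}
Suppose that $s_i\geq3$ for all $i$. Then the series $Z_\zeta(w)=\sum_{\mathbf d}Z_{\zeta,\mathbf d}(w)$ converges formally in $\mathbb{C}((N^{-1/2}))$. It is a class function of $w$, and it satisfies
\[ Z_\zeta(1)=N+O(N^{1/2}),\qquad Z_\zeta(r_iw)=\zeta_iZ_\zeta(w). \]
\end{prop}
\begin{proof}
By \eqref{eq:order}, only finitely many terms contribute to each power of $N$. Each term is a class function. For $w=1$ we have $\tr w=N$. The term with $\mathbf d=0$ is then $N$, and the other terms are $O(N^{1/2})$ by Proposition \ref{prop:decay}(1) applied to $L$.

For the last claim we may take $i=1$. Sum $\zeta_1^{-1}Z_{\zeta,\mathbf d}(r_1w)-Z_{\zeta,\mathbf d}(w)$ over $d_1\leq R$, with the other $d_i$ fixed. Writing $g=\zeta_1^{-1}r_1$, the result is
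\[ \E\Big[D_R(g)(\tr gw-\tr w)\prod_{i>1}\omega_{d_i}(\zeta_i^{-1}r_i)\Big]. \]
Apply Lemma \ref{lem:telescope}. We estimate the terms containing $W_\sigma(g;w)$ by Proposition \ref{prop:decay}(2), and the remaining term by \eqref{eq:order}. This shows that the expectation is
\[ O\big(N^{c'-\frac12R-\frac12\sum_{i>1}d_i}\big), \]
where $c'$ depends only on $L$ and $w$. Now sum over $d_2,\dots,d_m$ and let $R\to\infty$.
\end{proof}

\begin{cor}\label{cor:GB}
Suppose that $s_i\geq3$ for all $i$. Let $w\in F$ be written as a product of conjugates of the $r_i^{\pm1}$, in which $r_i$ has total exponent $e_i$.
\begin{enumerate}
\item If $w=1$, then every $e_i$ is zero.
\item If $L\cup J$ is bi-Legendrian and $J$ represents $w$, then
\[ s(J)+\sum_i(s_i-2)|e_i|\leq-2 . \]
\end{enumerate}
\end{cor}
\begin{proof}
Write $\zeta^e=\prod\zeta_i^{e_i}$. Since $Z_\zeta$ is a class function, Proposition \ref{prop:Z} lets us remove the conjugates one at a time. This gives $Z_\zeta(w)=\zeta^eZ_\zeta(1)$. If $w=1$, then $\zeta^e=1$ for all $\zeta$ because $Z_\zeta(1)\neq0$. This proves (1).

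In general, the coefficient of $N^1$ in $Z_\zeta(w)$ is $\zeta^e$. So some $Z_{\zeta,\mathbf d}(w)$ contains the monomial $\zeta^eN$. For this term we have $d_i\geq|e_i|$ for all $i$, and the exponent in \eqref{eq:order} is at least $1$. This proves (2).
\end{proof}

Part (2) has the form of the Gauss--Bonnet inequality in Gersten's weight test \cite{Gersten87}, with $2-s_i$ playing the role of the curvature of the $i$th 2-cell.

\subsection{Strictly two-sided handlebodies}

\begin{thm}\label{thm:main}
Let $X$ be a handlebody whose attaching link $L$ has a bi-Legendrian structure with $s\geq3$ on every component. Then $X$ is aspherical and $\pi_1(X)$ is word-hyperbolic. In particular this holds if $X$ is strictly two-sided.
\end{thm}
\begin{proof}
The handlebody is homotopy equivalent to the complex $C$ of the presentation $\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle$. Let $Y$ be a finite connected subcomplex of the universal cover $\widetilde C$. Its 1-skeleton immerses in the rose $C^{(1)}$, so it embeds in a finite cover $\Gamma$ of the rose \cite{Stallings}. Let $M'\to M$ be the corresponding cover.

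A 2-cell of $Y$ is specified by an index $i$ and a vertex of $Y$ at which $r_i$ lifts to a loop. So distinct 2-cells determine distinct degree one lifts of the $K_i$ to $M'$. These lifts form a bi-Legendrian link $L'$ whose spreads are all at least $3$, and whose presentation complex is homotopy equivalent to $\Gamma\cup Y$. We will apply Corollary \ref{cor:GB} to $L'$.

Given a map $S^2\to\widetilde C$, choose $Y$ to contain its image. Take the preimages of the centers of the 2-cells. They express $1\in\pi_1(\Gamma)$ as a product of conjugates of attaching words and their inverses, and the total exponents are the coefficients of the cellular 2-cycle carried by the sphere. These vanish by Corollary \ref{cor:GB}(1). So the Hurewicz isomorphism $\pi_2(\widetilde C)\to H_2(\widetilde C)$ is zero, and the simply connected 2-complex $\widetilde C$ is contractible.

For hyperbolicity we use Gersten's criterion \cite[Theorem 5.2]{Gersten96}: it suffices to find $\kappa$ such that every integral 1-cycle $\gamma$ in $\widetilde C$ bounds a 2-chain of $\ell^1$-norm at most $\kappa\|\gamma\|_1$. Every 1-cycle is a sum of embedded loops whose lengths add up to its norm, so we may take $\gamma$ to be an embedded loop.

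We first make some choices in $M$. For each $j$, fix a short arc crossing $S_j$ away from $L$, and make it Legendrian for both contact structures. Let $M^\circ$ be $M$ cut along the $S_j$. For each pair of distinct boundary spheres of $M^\circ$, fix an arc in $M^\circ\setminus L$ joining the corresponding short arcs. Also fix isotopies of $\xi_\pm$ which make this arc Legendrian, supported away from $L$ and $\partial M^\circ$. There are finitely many such arcs, so along each of them $\xi_+$ turns at least $-\kappa$ times relative to $\xi_-$, for some $\kappa$.

Now choose $Y$ to contain a nullhomotopy of $\gamma$. The manifold $M'$ has one copy of $M^\circ$ for each vertex of $\Gamma$, and $\gamma$ visits each vertex at most once. So we may perform the chosen isotopies independently in the copies that $\gamma$ visits. Concatenating the arcs gives a bi-Legendrian link $L'\cup J$, where $J$ represents $\gamma$ and $s(J)\geq-\kappa\|\gamma\|_1$.

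The nullhomotopy writes $\gamma$ as a product of conjugates of attaching words and their inverses. The total exponents form a 2-chain $e$ in $Y$ with boundary $\gamma$. By Corollary \ref{cor:GB}(2),
\[ \|e\|_1\leq-s(J)-2\leq\kappa\|\gamma\|_1 . \qedhere \]
\end{proof}

When $s_i=2$ the series $Z_\zeta$ need not converge. In one useful case a finite part of it is enough.

\begin{prop}\label{prop:basis}
Let $K_1\cup\dots\cup K_n\cup J\subset M$ be bi-Legendrian, where the $K_i$ represent a basis of $F$ and $s(K_i)\geq2$ for all $i$. Then $s(J)\leq-2$.
\end{prop}
\begin{proof}
Let $J$ represent a word $w$ of length $R$ in the basis $r_1,\dots,r_n$. Applying \eqref{eq:reproduce} in each variable gives $\E[\tr w\prod_iD_R(r_i)]=N$. The left side is a finite sum of terms $Z_{1,\mathbf d}(w)$, and each is $O(N^{-s(J)/2})$ by \eqref{eq:order}.
\end{proof}

So if some of the 2-handles of a two-sided handlebody are attached along a basis of $F$, then there are no others. The construction of Akbulut and Yasui \cite{AY}, applied to the trace of a framed link in $S^3$, produces Stein handlebodies with such a basis and with further 2-handles. No construction of that form can work for both orientations.

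\section{Handlebodies with one 1-handle}\label{sec:one}

The results so far depend only on the homotopy classes of the attaching circles, so they cannot tell a Mazur manifold from $B^4$. For this we use the theorem of Dynnikov and Prasolov \cite{DP} that a minimal rectangular diagram of a link in $S^3$ maximizes $tb$ for both the link and its mirror. The two numbers given by a diagram sum to minus its complexity. Hence a bi-Legendrian link in $S^3$ has arc index at most $-\sum s_i$.

\begin{thm}\label{thm:core}
A bi-Legendrian knot $K\subset S^1\times S^2$ with $s(K)>0$ is smoothly isotopic to $S^1\times\{pt\}$.
\end{thm}
\begin{proof}
Let $d\geq0$ be the winding number of $K$. By Corollary \ref{cor:easy} it is nonzero. If $d\geq2$, then $K$ has two degree one lifts to the $d$-fold cover, both homotopic to a generator. This also contradicts Corollary \ref{cor:easy}, so $d=1$.

Stabilize until $s(K)=0$. The two contact framings now agree, so the Legendrian push-offs of $K$ for $\xi_+$ and $\xi_-$ are isotopic in the complement of $K$. We obtain a bi-Legendrian link $L=K\cup K'$ with both spreads zero.

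Choose a nonseparating sphere $S$ meeting $L$ transversely in as few points as possible. This number is even and positive. We will show that $K$ meets $S$ once, and the theorem will then follow from the light bulb trick. We may assume that $|L\cap S|\geq4$.

The exterior of $L$ is irreducible, since every nonseparating sphere meets $L$ and neither component lies in a ball. The punctured sphere $P$ obtained from $S$ is incompressible in the exterior. Indeed, a compression would give two spheres meeting $L$ in fewer points, and one of them would be nonseparating.

Perturb $S$ to be convex for both $\xi_+$ and $\xi_-$, and cut along it to get a tangle $T\subset S^2\times[0,1]$. Stack $j$ copies of $T$, and cap off the two ends with balls containing fixed tangles whose exteriors are irreducible and boundary-irreducible. Such tangles exist by \cite[Theorem 1.1]{Myers}. We obtain links $L_j\subset S^3$ whose exteriors contain $j+1$ disjoint incompressible copies of $P$.

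The stack embeds in a finite cover of $S^1\times S^2$, so it is tight for both contact structures. Extend both structures over the two balls by fixed tight structures. By Eliashberg's uniqueness theorem for tight structures on punctured 3-spheres \cite{Eliashberg92}, the results are tight. After isotopies inside the two balls, chosen independently of $j$, the link $L_j$ is bi-Legendrian.

Each copy of $T$ contributes $s(K)+s(K')=0$ to the total spread of $L_j$, so this total is independent of $j$. The $L_j$ therefore have bounded arc index, and they fall into finitely many link types.

In a compact 3-manifold, any sufficiently large family of disjoint incompressible surfaces of bounded first Betti number, none a boundary-parallel disk or annulus, contains two parallel surfaces \cite{FF}. So for large $j$, two copies of $P$ are parallel in the exterior of $L_j$. Every strand between them runs from one to the other. Hence no strand of $T$ has both ends on the lower sphere, and by counting endpoints none has both ends on the upper sphere. All intersections of $K$ with $S$ thus have the same sign. Since $d=1$, there is only one.
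\end{proof}

\begin{cor}\label{cor:mazur}
A two-sided handlebody with at most one 1-handle is diffeomorphic to $B^4$ or $S^1\times B^3$.
\end{cor}
\begin{proof}
If there are no 1-handles, Corollary \ref{cor:easy} rules out 2-handles. If there is one, then every attaching circle is isotopic to $S^1\times\{pt\}$ by Theorem \ref{thm:core}. By Corollary \ref{cor:easy} there is at most one such circle, and its 2-handle cancels the 1-handle.
\end{proof}

We expect that strictness is needed only for hyperbolicity.

\begin{conjecture}\label{conj}
Every two-sided handlebody is aspherical, and every simply connected one is diffeomorphic to $B^4$.
\end{conjecture}

\end{document}
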